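\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\wh}{\widehat}
\newcommand{\one}{\mathbf 1}
\newcommand{\bP}{\mathbf P}
\newcommand{\bp}{\mathbf p}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{Convex sets as bilinear Fourier multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the indicator of every convex subset of the plane is a
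bilinear Fourier multiplier from $L^{p_1}(\R)\times L^{p_2}(\R)$ to
$L^{p_3'}(\R)$ whenever $2<p_1,p_2,p_3<\infty$ and
$1/p_1+1/p_2+1/p_3=1$. The bound depends only on the exponents.
Earlier results covered the disc, the parabola, and other sets whose
tangents approach the degenerate directions in a prescribed way.
We deduce the theorem from a uniform bound for the region under an
arbitrary nondecreasing $1$-Lipschitz graph. The proof cuts the frequency
axis at the doubling times of the graph. Abel summation, the variational
Carleson theorem and a localized square function control the resulting
blocks, whatever their lengths.
\end{abstract}
\maketitle

\section{Introduction}

Multiplication of two functions adds their frequencies. A bilinear
Fourier multiplier can be used to keep only the pairs of frequencies
that lie in a given region of the plane. For which regions does
H\"older's inequality survive this truncation? We show that, in the open
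local $L^2$ range, convexity alone is enough.

For $m\in L^\infty(\R^2)$ and Schwartz functions $f,g,h$ on $\R$, put
\[
 B_m(f,g)(x)=\iint m(\xi,\eta)\wh f(\xi)\wh g(\eta)
 e^{2\pi ix(\xi+\eta)}\,d\xi\,d\eta,\qquad
 \Lambda_m(f,g,h)=\int_\R B_m(f,g)\,\overline h .
\]
The open local $L^2$ range consists of the triples $\bp=(p_1,p_2,p_3)$ with
\begin{equation}\label{eq:range}
 2<p_1,p_2,p_3<\infty,\qquad \frac1{p_1}+\frac1{p_2}+\frac1{p_3}=1.
\end{equation}
Let $\|m\|_\bp$ be the least $C$ such that
$|\Lambda_m(f,g,h)|\le C\|f\|_{p_1}\|g\|_{p_2}\|h\|_{p_3}$. This is the
norm of $B_m:L^{p_1}\times L^{p_2}\to L^{p_3'}$. For $m=1$ we have
$B_m(f,g)=fg$. If $m$ is the indicator of a half-plane, $B_m$ is
essentially a bilinear Hilbert transform, bounded by the theorem of Lacey
and Thiele \cite{LT97}. Their estimate deteriorates as the slope of the
boundary approaches one of the degenerate values $0$, $\infty$, $-1$.
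Thiele \cite{Th} obtained the first uniform estimate, and Grafakos and Li
\cite{GL1} proved uniform bounds in the range \eqref{eq:range}. See
Uraltsev and Warchalski \cite{UW} for the full range.

Curved boundaries are fatal in the linear theory: by Fefferman's theorem
\cite{Fe}, the disc is an $L^p(\R^2)$ multiplier only for $p=2$.
The bilinear theory is different. Muscalu \cite{Mu} proved bounds for
the parabola, Grafakos and Li \cite{GL2} for the disc, and Demeter and
Gautam \cite{DG} for a lacunary polygon. Lipschitz curves that stay away
from the degenerate directions are treated by Chen, Hsu and Lin
\cite{CHL}. These results raise the question whether \emph{every} convex
set is a bilinear multiplier in the range \eqref{eq:range}. Saari and
Thiele \cite{ST} took up this question and obtained bounds for an
exponential boundary and for paraproducts satisfying a higher-order
lacunarity condition. Ciccone \cite{Ci} treated further classes of convex
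curves. All these results restrict the way in which the tangent
approaches a degenerate direction. On a general convex curve, the arcs
on which the slope lies between $2^{-j-1}$ and $2^{-j}$ can have
arbitrary lengths. To our knowledge, the general case has remained open.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For every $\bp$ satisfying \eqref{eq:range} there is a constant $C_\bp$
such that
\[
 \|\one_K\|_\bp\le C_\bp
\]
for every convex set $K\subset\R^2$, bounded or not.
\end{theorem}

In particular, the bound for a convex polygon does not depend on the
number of its sides. Section~\ref{sec:convex} extends the estimate to
quasiconcave symbols. We make no claim on or beyond the boundary of
\eqref{eq:range}, where some bounds are known for particular sets.

\subsection{Monotone graphs}

Convexity is used only to divide the boundary into a bounded number of
monotone arcs. The analytic content is the following statement.

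\begin{theorem}\label{thm:graph}
Let $\gamma:\R\to\R$ satisfy
\begin{equation}\label{eq:gamma}
 0\le\gamma(t)-\gamma(s)\le t-s\qquad(s<t).
\end{equation}
Then $\|\one_{\{\eta<\gamma(\xi)\}}\|_\bp\le C_\bp$ for every $\bp$
satisfying \eqref{eq:range}, with $C_\bp$ independent of $\gamma$.
\end{theorem}

The slope of $\gamma$ may move between $0$ and $1$ at any number of
places and scales. Linear functions $\gamma$ give back the uniform bounds
of \cite{GL1}, which are not used in the proof.

\subsection{Proof strategy and notation}

One step of the proof has a parallel in the work of Stylogiannis on N\"orlund
operators \cite[\S\S3--4]{St}. There a nondecreasing sequence with no
regularity is cut at the times when it doubles. The frequency blocks so
obtained have uncontrolled lengths. Nevertheless, Abel summation writes
a multiplier built from the sequence as an average of sharp partial sums
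with random cut points. A square function then accounts for the blocks,
and the Carleson operator for the values at the cuts.

We cut $\gamma$ in a similar way. For a height $\beta$, the blocks are the
intervals on which $|\gamma-\beta|$ passes from $2^k$ to $2^{k+1}$.
Unlike those in \cite{St}, their endpoints need not have finite lacunary
order. Moreover, the relevant height $\beta$ changes with the position
$x$, so the square function must be localized in space.
Section~\ref{sec:sq} proves the localized estimate.

Section~\ref{sec:tiles} expands $g$ alone into wave packets, following
the proof of Carleson's theorem by Lacey and Thiele \cite{LT00}. Their
notion of mass is replaced by the oscillation of the partial Fourier
integrals of $f$ and $h$, which the variational Carleson theorem
\cite{OSTTW} controls. Section~\ref{sec:tree} estimates a single tree by
a second Abel summation and proves Theorem~\ref{thm:graph}. Telescoping
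in a tree and counting the boundary points of its time support are
familiar from the uniform theory \cite{Th,MTT}.
Section~\ref{sec:convex} passes from graphs to convex sets.

We write $m(D)$ for the linear multiplier with symbol $m$, and
$P_\omega=\one_\omega(D)$. Dyadic intervals are half-open, $nJ$ is the
concentric $n$-fold dilate of $J$, and $M$ is the Hardy--Littlewood
maximal operator. The notation $X\lesssim Y$ means $X\le CY$, where $C$
depends at most on the exponents. By dominated convergence,
\begin{equation}\label{eq:limit}
 \|m\|_\bp\le\liminf_n\|m_n\|_\bp
 \quad\text{if $m_n\to m$ boundedly almost everywhere.}
\end{equation}

\section{Square functions on doubling-time blocks}\label{sec:sq}

Call an increasing homeomorphism $a$ of $\R$ \emph{expanding} if
$a(t)-a(s)\ge t-s$ for $s<t$, and fix such a map. For $f\in L^2$, a
bounded function $m$ and a bounded interval $\omega$, put
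\[
 m[f]=(m\circ a^{-1})(D)f,\qquad
 o_\omega f(x)=\sup_{[s,t]\subset\overline\omega}|P_{[a(s),a(t)]}f(x)|.
\]
If $m$ has bounded variation on $\R$ and vanishes outside
$\omega=[s_0,s_1]$, Abel summation gives
\begin{equation}\label{eq:abel}
 m[f]=-\int P_{[a(s_0),a(s)]}f\,dm(s),\qquad
 |m[f]|\le\Var(m)\,o_\omega f.
\end{equation}
Thus $m[f]$ is a signed average of partial Fourier integrals, cut at a
random point. The length of $a(\omega)$ plays no role.

The spatial localization is described as follows. A \emph{$k$-cell} is a
dyadic interval of length $2^{-k}$. A \emph{stack} over a $k_0$-cell $I$
is a sequence
\[
 I=E_{k_0}\supset E_{k_0+1}\supset\cdots
\]
in which $E_k$ is a union of $k$-cells and is empty for large $k$.
Its \emph{leaves} are the $(k+1)$-cells in $E_k\setminus E_{k+1}$,
$k\ge k_0$. They partition $I$. A function $u$ is \emph{$k$-controlled}
with constant $\mu$ if
\begin{equation}\label{eq:control}
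 \int_{nJ}|u|^2\le\mu^2n^{3/2}|J|
 \qquad\text{for every $k$-cell $J\subset E_k$ and every $n\ge1$.}
\end{equation}
When $\mu$ is not mentioned, it is an absolute constant.

\begin{theorem}[Local square function]\label{thm:sq}
Let $(E_k)$ be a stack over $I$, let $\beta\in\R$, $A_\pm\in[0,1]$ and
$\epsilon=1/100$, and put $W_k=\beta+2^k[-A_-,A_+]$. Suppose that
$o_{W_k}f$ is $k$-controlled with constant $\mu$ for every $k\ge k_0$.
Let $m_k$ be Lipschitz with constant $2^{-k}$, and suppose that $m_k$
vanishes at $\beta$ and outside $\beta+2^k[-A_-+\epsilon,A_+-\epsilon]$.
Then
\[
 \sum_{k\ge k_0}\int_{E_k}|m_k[f]|^2\lesssim\mu^2|I|.
\]
\end{theorem}

The proof applies Plancherel's theorem on each $E_k$ and telescopes.
We first bound the errors caused by the boundary of $E_k$. Put
\[
 e_k=2^{-k}\sum_L(2^k|L|)^{3/4}\qquad(k\ge k_0),
\]
where $L$ runs over $I$ and the leaves of length at least $2^{-k}$.

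\begin{lemma}[Boundary terms]\label{lem:boundary}
\begin{enumerate}[label=(\roman*)]
\item One has $2^{-k}\#\partial E_k\le2e_k$ and
$\sum_{k\ge k_0}e_k\lesssim|I|$.
\item Let $b$ be Lipschitz, with $|b|\lesssim1$, $|b'|\lesssim2^{-k}$ and
$\Var(b)\lesssim1$. If $u,v\in L^2$ are $k$-controlled, then
\[
 \big|\langle b[\one_{E_k^c}u],\one_{E_k}v\rangle\big|\lesssim e_k.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The set $I\setminus E_k$ is the union of the leaves of length at least
$2^{-k}$, which gives the first bound in (i). For fixed $L$, the sum of
$2^{-k}(2^k|L|)^{3/4}$ over $2^{-k}\le|L|$ is $O(|L|)$. Since the leaves
partition $I$, the second bound follows.

For (ii), rescale so that $k=0$, and write $E=E_0$, which we may assume
nonempty. Since $a^{-1}$ is increasing and $1$-Lipschitz, the derivative
of $b\circ a^{-1}$ is bounded in $L^1\cap L^\infty$, hence in $L^2$.
Away from the origin, the convolution kernel $K$ of $b[\,\cdot\,]$
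therefore satisfies $\int|xK(x)|^2\,dx\lesssim1$. Let $J_l=[l,l+1)$.
The Hilbert--Schmidt bound for $|l-l'|\ge2$, and Plancherel's theorem for
$|l-l'|=1$, give
\[
 \big\|b[\one_{J_l}u]\big\|_{L^2(J_{l'})}
 \le\frac{\kappa_{l'-l}}{|l'-l|}\,u_l,\qquad
 u_l=\|u\|_{L^2(J_l)},\qquad\sum_{n\ne0}\kappa_n^2\lesssim1.
\]
As $\|v\|_{L^2(J_{l'})}\lesssim1$ for $J_{l'}\subset E$, it suffices to bound
\begin{equation}\label{eq:double}
 \sum_{J_l\subset E^c}u_l\sum_{J_{l'}\subset E}\frac{\kappa_{l'-l}}{|l'-l|}.
\end{equation}

Fix a component $H$ of $E^c$ and $N\in\{1,2,4,\ldots\}$. Consider the
cells $J_l\subset H$ for which $\min_{J_{l'}\subset E}|l-l'|$ lies in
$[N,2N)$. There are $O(N)$ of them, and each is within distance $2N$ of
one of the at most two cells of $E$ adjacent to $H$. By
\eqref{eq:control}, they satisfy
\[
 \sum u_l^2\lesssim N^{3/2},\qquad \sum u_l\lesssim N^{5/4}.
\]
The inner sum in \eqref{eq:double} is $O(N^{-1/2})$ by Cauchy--Schwarz,
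so these cells contribute $O(N^{3/4})$. A bounded component thus
contributes $O(|H|^{3/4})$. It is a union of leaves $L$ with $|L|\ge1$,
and $|H|^{3/4}\le\sum_{L\subset H}|L|^{3/4}$.

For each of the two unbounded components, the terms with $N\le|I|$
contribute $O(|I|^{3/4})$. For $N>|I|$, apply Cauchy--Schwarz in $l$ with
$l'$ fixed. This gives $O(N^{-1/4})$ for each of at most $|I|$ values of
$l'$. Summing over these $N$ gives $O(|I|^{3/4})$ again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
Take $\mu=1$ and $\beta=0$. Since $m_k(0)=0$, the restrictions of $m_k$
to the two half-lines satisfy the same hypotheses. The two cases are
symmetric, so assume that $m_k$ is supported in $[0,2^k(A-\epsilon)]$,
where $A=A_+>\epsilon$. With $s=\eta/(2^kA)$, define
\[
 \pi_k(\eta)=(1-s)\one_{[0,1]}(s),\qquad
 q_k(\eta)=\frac{\epsilon\,m_k(\eta)}{1-s},\qquad
 b_k(\eta)=\begin{cases}
 1,&s\le0,\\ (1-2s)/(1-s),&0\le s\le\frac12,\\ 0,&s\ge\frac12.
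 \end{cases}
\]
On the support of $m_k$ we have $|m_k|\le s$ and $1-s\ge\epsilon$.
Hence $|q_k|\le s$ and $0\le b_k\le1-s$ for $0\le s\le1$. It follows that
\[
 b_k^2+|q_k|^2\le1,\qquad b_k\pi_k=\pi_{k-1},\qquad
 q_k\pi_k=\epsilon\,m_k\qquad\text{on }\R.
\]
Both $b_k$ and $q_k$ are admissible in Lemma~\ref{lem:boundary}(ii).

Put $u_k=\pi_k[f]$. By \eqref{eq:abel}, the functions $u_k$, $u_{k-1}$
and $m_k[f]$ are $k$-controlled. Plancherel's theorem gives
\[
 \|\one_{E_k}b_k[\one_{E_k}u_k]\|_2^2
 +\|\one_{E_k}q_k[\one_{E_k}u_k]\|_2^2\le\|\one_{E_k}u_k\|_2^2.
\]
Now $b_k[\one_{E_k}u_k]=u_{k-1}-b_k[\one_{E_k^c}u_k]$. Expanding the
square and applying Lemma~\ref{lem:boundary}(ii) to the mixed term shows
that the first term on the left is at least
$\|\one_{E_k}u_{k-1}\|_2^2-Ce_k$. The second term is treated in the same
way. Consequently,
\[
 \epsilon^2\int_{E_k}|m_k[f]|^2
 \le\int_{E_k}|u_k|^2-\int_{E_k}|u_{k-1}|^2+Ce_k.
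\]
The sum of the right side over $k\ge k_0$ is at most
\[
 \sum_k\int_{E_k\setminus E_{k+1}}|u_k|^2+C\sum_ke_k.
\]
Each leaf $L\subset E_k\setminus E_{k+1}$ is half of a $k$-cell in $E_k$,
so $\int_L|u_k|^2\lesssim|L|$. The first sum is therefore $O(|I|)$, and
so is the second by Lemma~\ref{lem:boundary}(i).
\end{proof}

\section{Tiles and the counting estimates}\label{sec:tiles}

Replacing $\gamma(\xi)$ by $(1-\delta)\gamma(\xi)+\delta\xi$ and using
\eqref{eq:limit}, we may assume in Theorem~\ref{thm:graph} that $\gamma$
is an increasing homeomorphism of $\R$. Put
\[
 \alpha=\gamma^{-1},\qquad\tau(\eta)=\alpha(\eta)+\eta.
\]
Both maps are expanding, and $\tau(t)-\tau(s)\ge2(t-s)$ for $s<t$.
From now on, $m[f]$ and $o_\omega f$ are formed with $a=\alpha$, whereas
$m[h]$ and $o_\omega h$ are formed with $a=\tau$.

\subsection{The model form}

A \emph{tile} is a product $P=I_P\times\omega_P$ of dyadic intervals with
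$|I_P||\omega_P|=1$. Write $P\le Q$ if $I_P\subset I_Q$ and
$\omega_Q\subset\omega_P$. Two tiles that intersect are comparable.
Let $\eta_\omega$ be the left endpoint of $\omega$ and $c(I)$ the centre
of $I$. Fix a Schwartz function $\phi$ such that $0\le\wh\phi\le1$,
$\wh\phi=1$ on $[-0.09,0.09]$, and $\wh\phi$ is supported in
$[-0.1,0.1]$. Set
\[
 \phi_P(x)=|I_P|^{-1/2}\phi\Big(\frac{x-c(I_P)}{|I_P|}\Big)
 e^{2\pi i(\eta_{\omega_P}+|\omega_P|/4)x}.
\]
Its spectrum lies in $\eta_{\omega_P}+|\omega_P|[0.15,0.35]$. For a fixed
dyadic $\omega$, expansion in a Fourier series on $\omega$ gives
\begin{equation}\label{eq:frame}
 \sum_{\omega_P=\omega}\langle g,\phi_P\rangle\phi_P=\psi_\omega(D)g
 \quad\text{in }L^2,\qquad
 \psi_\omega(\eta)=\wh\phi\Big(\frac{\eta-\eta_\omega}{|\omega|}-\frac14\Big)^2.
\end{equation}

Fix smooth functions $\theta,\vartheta$ with values in $[0,1]$. We
require that $\theta\ne0$ be supported in $[0.91,0.92]$, and that
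$\vartheta$ be supported in $[0.52,0.93]$ and equal to one on
$[0.53,0.92]$. Put
$\theta_\omega(\eta)=\theta((\eta-\eta_\omega)/|\omega|)$, and define
$\vartheta_\omega$ likewise. For a finite set $\bP$ of tiles and
$f,g,h\in L^2$, let
\[
 \Lambda_\bP(f,g,h)=\sum_{P\in\bP}\langle g,\phi_P\rangle
 \int_\R\phi_P\;\theta_{\omega_P}[f]\;\overline{\vartheta_{\omega_P}[h]}.
\]

\begin{proposition}[Reduction to the model]\label{prop:model}
Theorem~\ref{thm:graph} follows from the estimate
\begin{equation}\label{eq:model}
 |\Lambda_\bP(f,g,h)|\lesssim\|f\|_{p_1}\|g\|_{p_2}\|h\|_{p_3}
\end{equation}
for Schwartz functions, uniformly in $\bP$ and $\gamma$.
\end{proposition}

\begin{proof}
Let $\omega=\omega_P$. A frequency of $\phi_P\,\theta_\omega[f]$ has the
form $\alpha(\eta_1)+\eta$, where $\eta_1$ is in the support of
$\theta_\omega$ and $\eta$ is in the spectrum of $\phi_P$. Since
$\eta<\eta_1$,
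\[
 \tau\Big(\frac{\eta+\eta_1}2\Big)\le\tau(\eta_1)-(\eta_1-\eta)
 =\alpha(\eta_1)+\eta\le\tau(\eta_1).
\]
The frequency therefore lies in $\tau(\eta_\omega+|\omega|[0.53,0.92])$,
and $\vartheta_\omega[h]$ may be replaced by $h$ in $\Lambda_\bP$.
By \eqref{eq:frame}, \eqref{eq:model} and \eqref{eq:limit}, the symbols
\[
 \sum_{2^{k_1}\le|\omega|\le2^{k_2}}\theta_\omega(\gamma(\xi))\psi_\omega(\eta)
\]
have uniformly bounded norms. The norm and condition \eqref{eq:gamma} are
invariant under translations and isotropic dilations of the frequency
plane. The same bound thus holds when each $\omega$ is replaced by
$y+\lambda\omega$, with $y\in\R$ and $1\le\lambda\le2$.

Average over $y\in[0,\lambda2^{k_2}]$. The terms with intervals of length
$d=\lambda2^k$ become
\[
 \Theta\Big(\frac{\gamma(\xi)-\eta}d\Big),\qquad
 \Theta(s)=\int\theta(s+t)\,\wh\phi\big(t-\tfrac14\big)^2\,dt.
\]
Here $\Theta\ge0$ is nonzero and supported in $[0.56,0.77]$. Integrate
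against $d\lambda/\lambda$ and let $k_1\to-\infty$, $k_2\to\infty$. The
symbols converge boundedly to
$\one_{\{\eta<\gamma(\xi)\}}\int_0^\infty\Theta(s)\,ds/s$, and
\eqref{eq:limit} applies.
\end{proof}

\subsection{Energy and mass}

A \emph{tree} with top $(I_T,\beta)$, where $I_T$ is dyadic and
$\beta\in\R$, is a finite set $T$ of tiles with $I_P\subset I_T$ and
$\beta\in\omega_P$. It is an \emph{upper tree} if $\beta$ lies in the
upper half of every $\omega_P$. In an upper tree, packets of different
scales have disjoint spectra. Hence \eqref{eq:frame} and duality give
\begin{equation}\label{eq:bessel}
 \sum_{P\in T}|\langle g,\phi_P\rangle|^2\le\|g\|_2^2,\qquad
 \Big\|\sum_{P\in T}c_P\phi_P\Big\|_2^2\le\sum_{P\in T}|c_P|^2.
\end{equation}
Define the \emph{energy} of $g$ and the \emph{mass} of $f$ on $\bP$ by
\begin{align*}
 \cE_g(\bP)&=\sup_{\substack{T\subset\bP\\ \text{upper tree}}}
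 \Big(\frac1{|I_T|}\sum_{P\in T}|\langle g,\phi_P\rangle|^2\Big)^{1/2},\\
 \cM_f(\bP)&=\sup_{P\in\bP}\ \sup_{Q\ge P}\ \sup_{j\ge0}\ 2^{-j/4}
 \Big(\frac1{|2^jI_Q|}\int_{2^jI_Q}(o_{\omega_Q}f)^2\Big)^{1/2}.
\end{align*}
The mass $\cM_h$ is defined by the same formula. These quantities are
finite for $L^2$ functions and decrease when tiles are removed.

We use two published results. The first is the energy lemma of Lacey and
Thiele \cite[Proposition~3.2]{LT00}.
\begin{enumerate}[label=(\Alph*)]
\item From any finite $\bP$ with $\cE_g(\bP)>0$ one can remove a union of
trees with $\sum|I_T|\lesssim\cE_g(\bP)^{-2}\|g\|_2^2$, so that the
energy of the remainder is at most $\cE_g(\bP)/2$.
\end{enumerate}
In \cite{LT00} the top of a tree is a tile. This gives the same energy,
since the maximal tiles of an upper tree have disjoint time intervals and
serve as tops. The second result is the variational Carleson theorem of
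Oberlin, Seeger, Tao, Thiele and Wright \cite[Theorem~1.2]{OSTTW}.
\begin{enumerate}[label=(\Alph*),start=2]
\item If $q>2$ and $q'<p<\infty$, then
$\|V_qf\|_p\le C_{p,q}\|f\|_p$, where
\[
 V_qf(x)=\sup_{N}\ \sup_{\xi_0<\cdots<\xi_N}
 \Big(\sum_{j=1}^N|P_{[\xi_{j-1},\xi_j]}f(x)|^q\Big)^{1/q}.
\]
\end{enumerate}
By Fatou's lemma, (B) extends from Schwartz functions to $L^2\cap L^p$.
We need only $p=q$.

\begin{lemma}[Selection of trees]\label{lem:select}
Let $2<q<\infty$ and $s>0$, and let $F\subset\R$ have finite measure.
If $|f|\le\one_F$, then from any finite $\bP$ one can remove a union of
trees with
\[
 \sum|I_T|\le C_q\,s^{-q}|F|
\]
so that $\cM_f\le s$ on the remainder. The same statement holds for
$\cM_h$ if $|h|\le\one_F$, and for $\cE_g$ if $|g|\le\one_F$.
\end{lemma}

\begin{proof}
\emph{Mass.} For each $P\in\bP$ with $\cM_f(\{P\})>s$, choose $Q\ge P$
and $j\ge0$ such that
\begin{equation}\label{eq:heavy}
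 \frac1{|2^jI_Q|}\int_{2^jI_Q}(o_{\omega_Q}f)^q>(2^{j/4}s)^q.
\end{equation}
This is possible by H\"older's inequality. Let $\cQ$ consist of the
maximal tiles among those chosen. They are pairwise disjoint. For each
$Q\in\cQ$, remove the tree $\{P\in\bP:P\le Q\}$. The remainder has mass
at most $s$.

Let $\cQ_j$ be the set of $Q\in\cQ$ satisfying \eqref{eq:heavy}. Select
greedily, in order of decreasing $|I_Q|$, a subfamily $\cQ_j'$ whose
rectangles $2^jI_Q\times\omega_Q$ are disjoint. For each $Q\in\cQ_j$
there is then a $Q'\in\cQ_j'$ with $\omega_{Q'}\subset\omega_Q$ and
$I_Q\subset2^{j+2}I_{Q'}$. Tiles assigned to the same $Q'$ have
intersecting frequency intervals, so their time intervals are disjoint.
Therefore
\[
 \sum_{Q\in\cQ_j}|I_Q|\le4\sum_{Q\in\cQ_j'}|2^jI_Q|
 \le\frac4{(2^{j/4}s)^q}\int\sum_{Q\in\cQ_j'}\one_{2^jI_Q}(o_{\omega_Q}f)^q
 \le\frac{4\|V_qf\|_q^q}{(2^{j/4}s)^q}.
\]
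The last step uses that, at each point, the intervals $\alpha(\omega_Q)$
occurring in the sum are disjoint. Apply (B) and sum over $j$. The proof
for $h$ is identical.

\smallskip\noindent\emph{Energy.}
For an upper tree $T$, apply \eqref{eq:bessel} to $g\one_{3I_T}$. The
decay of $\phi$ gives
$|\langle g\one_{(3I_T)^c},\phi_P\rangle|\lesssim|I_P|^{3/2}/|I_T|$, and
the squares of these numbers sum to $O(|I_T|)$. Hence $\cE_g(\bP)\le C$
with an absolute $C$. For $s\ge C$ nothing has to be removed. For $s<C$,
iterate (A) until the energy is at most $s$. The total length of the tops
is $O(s^{-2}|F|)$, which is at most $C_qs^{-q}|F|$.
\end{proof}

\section{The tree estimate and the graph theorem}\label{sec:tree}

\subsection{A single tree}

\begin{theorem}[Tree estimate]\label{thm:tree}
For every tree $T$ and all $f,g,h\in L^2$,
\[
 |\Lambda_T(f,g,h)|\le C\,\cM_f(T)\,\cE_g(T)\,\cM_h(T)\,|I_T|,
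\]
where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
Let the top be $(I,\beta)$, with $|I|=2^{-k_0}$. By homogeneity, assume
that the energy and both masses are at most one. Put
$c_P=\langle g,\phi_P\rangle$. A single tile is an upper tree, so
$|c_P|\le|I_P|^{1/2}$.

Splitting $T$ into $300$ subtrees, we may assume that $T$ is nonempty,
that the integers $\log_2|\omega_P|$ are congruent modulo $3$, and that
for a fixed $i\in\{0,\ldots,99\}$,
\begin{equation}\label{eq:position}
 \frac i{100}\le\frac{\beta-\eta_{\omega_P}}{|\omega_P|}<\frac{i+1}{100}
 \qquad(P\in T).
\end{equation}
Let $T_k$ be the set of $P\in T$ with $|\omega_P|=2^k$. Its tiles have a
common frequency interval $\omega_k$. Put
\[
 g_k=\sum_{P\in T_k}c_P\phi_P,\qquad f_k=\theta_{\omega_k}[f],\qquad
 h_k=\vartheta_{\omega_k}[h].
\]
If $T_k$ is empty, interpret $\theta_{\omega_k}$ and
$\vartheta_{\omega_k}$ as zero. Then
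$\Lambda_T=\sum_k\int g_kf_k\overline{h_k}$.

\smallskip\noindent\emph{The stack of the tree.}
For $k\ge k_0$, let $E_k$ be the union of the $k$-cells that contain some
$I_P$ with $P\in T$. This is a stack over $I$. Put
\[
 A_-=\frac i{100},\qquad A_+=\frac{99-i}{100},\qquad
 W_k=\beta+2^k[-A_-,A_+].
\]
Suppose that a $k$-cell $J$ contains $I_P$. Then $2^k\le|\omega_P|$, and
\eqref{eq:position} gives $W_k\subset\omega_P$. Hence $W_k$ is covered by
at most two dyadic intervals $\omega\subset\omega_P$ of length $2^k$, and
each satisfies $J\times\omega\ge P$. By the definition of mass,
$o_{W_k}f$ and $o_{W_k}h$ are $k$-controlled.

The supports of $\theta_{\omega_k}$ and $\vartheta_{\omega_k}$ lie in
$\beta+2^k[-A_-+0.06,A_+-0.06]$. Thus $f_k$ and $h_k$ are $k$-controlled,
by \eqref{eq:abel}. Call $(r_k)_{k\ge k_0}$ a \emph{block sequence} if it
has the form $(Cm_k[f])$ or $(Cm_k[h])$, with $C$ absolute and $m_k$ as
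in Theorem~\ref{thm:sq}. Every block sequence satisfies
\begin{equation}\label{eq:block}
 \sum_k\int_{E_k}|r_k|^2\lesssim|I|.
\end{equation}

If $u$ and $v$ are $k$-controlled and $y\in\partial E_k$, then
\eqref{eq:control}, applied to the cell of $E_k$ with endpoint $y$, gives
\begin{equation}\label{eq:edge}
 \int_\R(1+2^k|x-y|)^{-3}|u(x)v(x)|\,dx\lesssim2^{-k}.
\end{equation}
The decay of $\phi$ gives $|g_k(x)|\lesssim(1+2^k\dist(x,E_k))^{-3}$.
By \eqref{eq:edge} and Lemma~\ref{lem:boundary}(i),
\[
 \sum_k\int_{E_k^c}|g_kf_kh_k|\lesssim\sum_k2^{-k}\#\partial E_k\lesssim|I|.
\]
It remains to estimate $\sum_k\int_{E_k}g_kf_k\overline{h_k}$.

If $i\le49$ or $i\ge94$, both $\theta_{\omega_k}$ and
$\vartheta_{\omega_k}$ vanish at $\beta$. Then $(f_k)$ and $(h_k)$ are
block sequences. Since $|g_k|\lesssim1$, Cauchy--Schwarz and
\eqref{eq:block} finish the proof in this case.

\smallskip\noindent\emph{Reduction to nested windows.}
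Assume from now on that $50\le i\le93$. Then $T$ is an upper tree,
$A_\pm\ge0.06$, and the spectrum of $g_k$ lies in $\beta-2^k[0.15,0.8]$.
In particular, $\sum_P|c_P|^2\le|I|$. The decay of $\phi$ also gives
\[
 \sum_{J\ \text{a $k$-cell}}|J|\sup_J|g_{k-j}|^2
 \lesssim\sum_{P\in T_{k-j}}|c_P|^2\qquad(j\ge0).
\]
Hence, if $(r_k)$ is a block sequence and each $z_k$ is $k$-controlled,
Cauchy--Schwarz and \eqref{eq:block} yield
\begin{equation}\label{eq:product}
 \sum_k\int_{E_k}|g_{k-j}\,r_kz_k|\lesssim|I|\qquad(j\ge0).
\end{equation}

Fix a smooth $\chi$ that equals one on $[-0.01,0.01]$ and is supported in
$[-0.02,0.02]$. For $k\in\mathbb Z$ put
\[
 \chi_k(\eta)=\chi(2^{-k}(\eta-\beta)),\qquad
 u_k=\chi_k[f],\qquad v_k=\chi_k[h].
\]
For $j\le k$, the functions $u_j$ and $v_j$ are $k$-controlled. The
following are block sequences:
\[
 f_k-\theta_{\omega_k}(\beta)u_k,\qquad
 h_k-\vartheta_{\omega_k}(\beta)v_k,\qquad
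 u_k-u_{k-j},\qquad v_k-v_{k-j}\qquad(1\le j\le10).
\]
By \eqref{eq:product}, up to an error $O(|I|)$ we are left with
\[
 S=\sum_{k\ge k_0}\int_{E_k}\widetilde g_k\,u_k\overline{v_k},\qquad
 \widetilde g_k=\theta_{\omega_k}(\beta)\vartheta_{\omega_k}(\beta)\,g_k.
\]

\smallskip\noindent\emph{Abel summation.}
Put $G_k=\sum_{j\le k}\widetilde g_j$ and $G=\sum_j\widetilde g_j$.
Summation by parts gives
\begin{equation}\label{eq:parts}
 S=\sum_{k\ge k_0}\int_{E_k\setminus E_{k+1}}G_k\,u_k\overline{v_k}
 -\sum_{k>k_0}\int_{E_k}G_{k-1}
 \big(u_k\overline{v_k}-u_{k-1}\overline{v_{k-1}}\big).
\end{equation}
Write $u_k\overline{v_k}-u_{k-1}\overline{v_{k-1}}=D_k+F_k$, where
\begin{align*}
 D_k&=(u_k-u_{k-1})\overline{(v_k-v_{k-10})}
      +(u_{k-1}-u_{k-10})\overline{(v_k-v_{k-1})},\\
 F_k&=(u_k-u_{k-1})\overline{v_{k-10}}+u_{k-10}\overline{(v_k-v_{k-1})}.
\end{align*}
By \eqref{eq:product},
\begin{equation}\label{eq:recent}
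 \sum_k\int_{E_k}|(G_{k-1}-G_{k-10})F_k|\lesssim|I|.
\end{equation}

By \eqref{eq:bessel}, $\|G\|_2^2\le|I|$. The scales of $T$ differ by
factors of at least $8$, so the spectra of the $\widetilde g_j$ are
separated. Thus $G_j$ is the convolution of $G$ with a modulation of a
fixed Schwartz kernel, dilated to a scale comparable to $2^{-j}$. For a
$k$-cell $J$ and $j\le k$, it follows that
\begin{equation}\label{eq:maximal}
 |G_j(x)|\lesssim(1+2^k\dist(x,J))\,\Gamma(J),\qquad
 \Gamma(J):=\inf_JMG.
\end{equation}

\smallskip\noindent\emph{The spectral gap.}
The Fourier transform of the integrable function $G_{k-10}F_k$ is
supported by frequencies of the form
\[
 \zeta=\eta+\alpha(\eta_1)-\tau(\eta_3)
      =\big(\alpha(\eta_1)-\alpha(\eta_3)\big)+(\eta-\eta_3)
      =\big(\tau(\eta_1)-\tau(\eta_3)\big)+(\eta-\eta_1).
\]
Here $|\eta-\beta|\le0.8\cdot2^{k-10}$. One of $\eta_1,\eta_3$ is within
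$0.02\cdot2^{k-10}$ of $\beta$, and the other is at distance at least
$2^k/200$ from $\beta$. Use the second expression for $\zeta$ if $\eta_3$
is the near point, and the third otherwise. Since $\alpha$ and $\tau$ are
expanding,
\[
 |\zeta|\ge2^k/200-2^{k-10}>2^k/250.
\]

Fix a Schwartz function $\rho$ of integral one with spectrum in
$[-1/500,1/500]$, and put $\rho_k(x)=2^k\rho(2^kx)$. Then
$\int(\rho_k*\one_{E_k})\,G_{k-10}F_k=0$, while
\[
 |\one_{E_k}-\rho_k*\one_{E_k}|(x)
 \lesssim\sum_{y\in\partial E_k}(1+2^k|x-y|)^{-4}.
\]
If $J_y$ denotes the $k$-cell of $E_k$ with endpoint $y$, then
\eqref{eq:edge} and \eqref{eq:maximal} give
\begin{equation}\label{eq:gap}
 \Big|\int_{E_k}G_{k-10}F_k\Big|
 \lesssim\sum_{y\in\partial E_k}|J_y|\,\Gamma(J_y).
\end{equation}

\smallskip\noindent\emph{Carleson embedding.}
Let $\mathcal J$ be the family of all $k$-cells $J\subset E_k$,
$k\ge k_0$. Call such a cell \emph{exposed} if it is not contained in
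$E_{k+1}$ or has an endpoint in $\partial E_k$. Put
\[
 \nu(J)=\int_J|D_k|+|J|\one_{\{J\text{ is exposed}\}}.
\]
Combining \eqref{eq:parts}, \eqref{eq:recent}, \eqref{eq:maximal} and
\eqref{eq:gap}, we obtain
\[
 |S|\lesssim|I|+\sum_{J\in\mathcal J}\nu(J)\Gamma(J).
\]

For $J_0\in\mathcal J$, the sets $E_k\cap J_0$ with $2^{-k}\le|J_0|$ form
a stack over $J_0$, and controlled functions remain controlled on it.
Each $D_k$ is a sum of two products of block sequences, so
Theorem~\ref{thm:sq} for this stack bounds the sum of the integrals
$\int_J|D_k|$ over $J\subset J_0$ by $C|J_0|$. An exposed cell
$J\subset J_0$ either contains a leaf of half its length or has an
endpoint in $\partial(E_k\cap J_0)$. Lemma~\ref{lem:boundary}(i) therefore
gives
\[
 \sum_{J\subset J_0}\nu(J)\lesssim|J_0|.
\]
For $t>0$, the maximal cells of $\mathcal J$ with $\Gamma(J)>t$ are
disjoint and lie in $I\cap\{MG>t\}$. Integrating in $t$, we conclude that
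\[
 \sum_{J\in\mathcal J}\nu(J)\Gamma(J)\lesssim\int_IMG
 \lesssim|I|^{1/2}\|G\|_2\le|I|.\qedhere
\]
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
By Proposition~\ref{prop:model}, it suffices to prove \eqref{eq:model}.
Choose $\delta>0$ such that $0<1/p_l\pm\delta<1/2$ for $l=1,2,3$.

\smallskip\noindent\emph{Bounded functions.}
Suppose first that $f,g,h$ are bounded by one and vanish outside sets of
measure at most $2^{n_1},2^{n_2},2^{n_3}$, respectively. For
$n\in\mathbb Z$ put
\[
 s_l(n)=\min_\pm2^{(n_l-n)(1/p_l\pm\delta)}
       =2^{(n_l-n)/p_l}\,2^{-\delta|n-n_l|}.
\]
For all sufficiently negative $n$, the set $\bP$ satisfies
\begin{equation}\label{eq:levels}
 \cM_f\le s_1(n),\qquad\cE_g\le s_2(n),\qquad\cM_h\le s_3(n).
\end{equation}
Given a set of tiles satisfying \eqref{eq:levels}, apply
Lemma~\ref{lem:select} three times, with $s=s_l(n+1)$ and with $1/q$ equal
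to the exponent $1/p_l\pm\delta$ that attains the minimum in $s_l(n+1)$.
This removes trees with $\sum|I_T|\lesssim2^n$, and the remainder
satisfies \eqref{eq:levels} with $n+1$ in place of $n$. We may take the
removed trees to be disjoint as sets of tiles. A tile that is never
removed has $\langle g,\phi_P\rangle=0$. Theorem~\ref{thm:tree} and
\eqref{eq:range} now give
\begin{equation}\label{eq:restricted}
 |\Lambda_\bP(f,g,h)|\lesssim\sum_n2^ns_1(n)s_2(n)s_3(n)
 =\sum_n\prod_{l=1}^32^{n_l/p_l}\,2^{-\delta|n-n_l|}.
\end{equation}

\smallskip\noindent\emph{Schwartz functions.}
Let $f^*$ be the decreasing rearrangement of $f$. Split $f$ into its
restrictions to the sets $\{f^*(2^j)<|f|\le f^*(2^{j-1})\}$,
$j\in\mathbb Z$. The $j$th set has measure at most $2^j$, and the numbers
$x_1(j)=2^{j/p_1}f^*(2^{j-1})$ satisfy
$\|x_1\|_{\ell^{p_1}}\lesssim\|f\|_{p_1}$. Split $g$ and $h$ in the same
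way, with sequences $x_2$ and $x_3$. The three series converge in $L^2$,
and $\Lambda_\bP$ is continuous on $L^2\times L^2\times L^2$. By
\eqref{eq:restricted} and the inequalities of H\"older and Young,
\[
 |\Lambda_\bP(f,g,h)|
 \lesssim\sum_n\prod_{l=1}^3\Big(\sum_j2^{-\delta|n-j|}x_l(j)\Big)
 \lesssim\prod_{l=1}^3\|x_l\|_{\ell^{p_l}}.
\]
This is \eqref{eq:model}.
\end{proof}

\section{Convex sets and quasiconcave symbols}\label{sec:convex}

The range \eqref{eq:range} is symmetric in the three exponents. We use
this symmetry to bring each part of a convex boundary into the form
\eqref{eq:gamma}.

\subsection{From graphs to convex sets}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The boundary of $K$ has measure zero, so we may assume that $K$ has
nonempty interior. Then $\one_K$ is an almost everywhere limit of
indicators of compact convex polygons without vertical sides. By
\eqref{eq:limit}, it suffices to treat such a polygon. Almost everywhere,
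\[
 \one_K=\one_I(\xi)\big(\one_{\{\eta<\gamma_+(\xi)\}}
                       -\one_{\{\eta<\gamma_-(\xi)\}}\big),
\]
where $I$ is an interval and $\gamma_\pm$ are piecewise linear with
monotone slopes. For each sign, divide $I$ into at most six intervals, on
each of which the slope $s$ stays in one of the ranges below:
\[
\begin{array}{c|cccccc}
 s&(-\infty,-2]&[-2,-1]&[-1,-\frac12]&[-\frac12,0]&[0,1]&[1,\infty)\\ \hline
 (i,j)&(3,1)&(1,3)&(2,3)&(3,2)&(1,2)&(2,1)
\end{array}
\]
Extend each arc linearly to a graph $\eta=\gamma_0(\xi)$ over $\R$, with
slopes in the same range. Multiplying a symbol by the indicator of an
interval in $\xi$ amounts to applying an interval projection to $f$.
These projections are uniformly bounded on $L^{p_1}$ by the M.~Riesz
theorem. It is therefore enough to bound
$\one_{\{\eta<\gamma_0(\xi)\}}$.

Put $(f_1,f_2,f_3)=(f,g,\overline h)$ and
$(\xi_1,\xi_2,\xi_3)=(\xi,\eta,-\xi-\eta)$. Then $\Lambda_m$ is the
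integral of $m\prod_l\wh{f_l}(\xi_l)$ over the plane
$\xi_1+\xi_2+\xi_3=0$. The measure is $d\xi_i\,d\xi_j$ for any $i\ne j$.
In these coordinates the graph has tangent vector $(1,s,-1-s)$. For the
pair $(i,j)$ in the table, the $i$th component has constant sign and is
bounded away from zero, and the ratio of the $j$th component to the $i$th
lies in $[0,1]$. The curve thus has the form $\xi_j=\gamma(\xi_i)$, with
$\gamma$ satisfying \eqref{eq:gamma}. Up to a null set, our region is
$\{\xi_j<\gamma(\xi_i)\}$ or its complement. Theorem~\ref{thm:graph},
with the functions and exponents permuted, bounds the former. H\"older's
inequality, which is the case $m=1$, then bounds the latter.
\end{proof}

\subsection{Quasiconcave symbols}

The uniformity in Theorem~\ref{thm:main} allows us to average over convex
sets and to dilate them.

\begin{corollary}\label{cor:quasi}
Let $\bp$ satisfy \eqref{eq:range}.
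\begin{enumerate}[label=(\roman*)]
\item If $m\ge0$ is bounded and $\{m>t\}$ is convex for every $t>0$, then
$\|m\|_\bp\le C_\bp\|m\|_\infty$.
\item If $K$ is convex and contains a neighbourhood of the origin, then
$B_{\one_{RK}}(f,g)\to fg$ in $L^{p_3'}$ as $R\to\infty$, for all
$f\in L^{p_1}$ and $g\in L^{p_2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), apply Theorem~\ref{thm:main} under the integral in
$m=\int_0^{\|m\|_\infty}\one_{\{m>t\}}\,dt$. For (ii), we have
$B_{\one_{RK}}(f,g)=fg$ for large $R$ when $f$ and $g$ are Schwartz
functions with compact spectra. Such functions are dense, and the
operators are uniformly bounded.
\end{proof}

\section*{Methodology}
This article was written by the language model Claude. Beyond classical
facts, the proofs rely only on the results (A) and (B) stated in
Section~\ref{sec:tiles}. The references on time-frequency analysis were
compiled from memory, and the statements about what was previously known
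are made to the best of our knowledge.

\end{document}
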